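\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\title{Polishability and isometric invariants in the absence of $E_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\M}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\inv}{^{-1}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\Sig}{\Sigma^1_1}
\newcommand{\Pii}{\Pi^1_1}
\newcommand{\Del}{\Delta^1_1}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\begin{document}

\begin{abstract}
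It is proved that a Borel subgroup of a Polish group is Polishable if and only
if $E_1$ is not Borel reducible to its coset equivalence relation. This extends
a theorem of Solecki from abelian to arbitrary subgroups. The dichotomy is shown
to persist in the analytic setting: (1) an analytic subgroup avoids $E_1$
exactly when Polishable subgroups separate it from all disjoint analytic sets,
and (2) an analytic equivalence relation avoids $E_1$ exactly when every
analytic set of inequivalent pairs is told apart by Borel invariants that are
separable Banach spaces up to isometry. Both statements are derived from a
structure theorem for analytic subgroupoids of Polish groupoids.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Some of the notions by which mathematical objects are compared are governed by a
topological group of transformations, and some are not. Suitably presented, two
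separable Banach spaces are isometric when an element of one fixed Polish group
carries the first onto the second. No such group is in sight for linear
isomorphism, where each map comes with a constant and the constants deteriorate
under composition. The same contrast appears in algebra. Some Borel subgroups of
a Polish group, such as $\ell_1$ in $\R^\om$, are {\em Polishable}, that is,
they carry a Polish group topology with the same Borel sets. Others, such as the
group of finitely supported sequences, do not. One would like to read off from a
classification problem alone on which side of this divide it falls. The means of
comparison is the following.

\begin{defi}
Let $E$ and $F$ be equivalence relations on standard Borel spaces $X$ and $Y$,
and let $R\subseteq X^2$. We write $(E,R)\leq_BF$ if there is a Borel map
$f\colon X\to Y$ such that
$$
xEy\ \Rightarrow\ f(x)Ff(y)\qquad\text{and}\qquad xRy\ \Rightarrow\ \neg f(x)Ff(y).
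$$
When $R$ is the complement of $E$, we write $E\leq_BF$ and say that $E$ is {\em
Borel reducible} to $F$.
\end{defi}

The version for pairs was used by Ferenczi, Louveau and Rosendal \cite{flr} to
prove that isomorphism of separable Banach spaces is a complete analytic
equivalence relation. Isometry is, by a theorem of Melleray \cite{mel}, complete
among the {\em orbit equivalence relations}, those induced by Borel actions of
Polish groups. That these two degrees differ rests on one fact. Let $E_1$ be the
relation of eventual agreement between sequences of reals. Then, as Kechris and
Louveau showed \cite[Theorem 4.2]{kl}, $E_1$ is not Borel reducible to any orbit
equivalence relation. In particular, if $H$ is a subgroup of a Polish group and
$E_1$ reduces to its coset relation, then $H$ is not Polishable.

Kechris and Louveau asked whether $E_1$ is the only obstruction of this kind.
For subgroups, Solecki gave a positive answer first for analytic ideals on $\om$
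\cite{s:ideals}, and then for abelian Borel subgroups and for increasing unions
of sequences of Polishable subgroups \cite{s:coset}. The general case was left
open.

We will here settle it. We also show that the answer does not really depend on
the objects being Borel, or on their being groups. There is a corresponding
dichotomy for all analytic subgroups and for all analytic equivalence relations,
the class to which isomorphism problems in functional analysis belong.

\section{Notation and concepts of descriptive set theory}

We refer to \cite{kec} for the classical theory and to \cite{gao} for the
effective theory. A Borel subset of, or Borel function on, an analytic set is by
definition the restriction of one defined on the ambient Polish space. We use
freely the Kuratowski--Ulam theorem for continuous open maps between Polish
spaces: a set with the Baire property is comeagre if and only if it is comeagre
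in the fibre over comeagre many points.

A property of sets is {\em $\Pii$ on $\Sig$} if, in any $\Sig$ family of sets,
it holds for a $\Pii$ set of parameters. By the first {\em reflection} theorem,
a $\Sig$ set with such a property is contained in a $\Del$ set with the same
property. The $\Del$ sets are coded by a $\Pii$ set of integers. If each point
of a $\Sig$ set has an integer witness to a $\Pii$ condition, then a witness can
be {\em selected} by a $\Del$ function, and dependent choices can be made in the
same way. All this relativises and so has boldface versions.

\begin{lemma}\label{effcover}
Let $\Phi$ be $\Pii$ on $\Sig$. Suppose $S$ is $\Sig$ and each non-empty $\Sig$
subset of $S$ has a non-empty $\Sig$ subset satisfying $\Phi$. Then $S$ is
covered by a $\Del$ sequence of sets satisfying $\Phi$.
\end{lemma}

\begin{proof}
The points of $S$ lying in no $\Del$ set satisfying $\Phi$ form a $\Sig$ set,
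which is empty by reflection. Now select.
\end{proof}

The {\em Gandy--Harrington topology} of a recursively presented Polish space is
generated by its $\Sig$ sets. It has a dense open Polish subspace, with the
usual Borel structure, and coordinate projections are continuous and open for
it.

\section{Groupoids, frames and gauges}

Let $\cG$ be a {\em Polish groupoid} over $X$. So the arrows and the objects
form Polish spaces $\cG$ and $X$, and the source and target maps $s,t$, the unit
map, inversion and composition are continuous. The product $\alpha\beta$ is
defined when $t(\alpha)=s(\beta)$. Let $\cH\subseteq\cG$ be an analytic
subgroupoid containing all units, and write $\cH|A$ for the set of its arrows
with both ends in $A$. The two examples to keep in mind are a subgroup of a
Polish group, where $X$ is a point, and an equivalence relation inside
$\cG=X^2$.

We say that {\em $E_1$ embeds into $\cG/\cH$} if there is a continuous
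$\cG$-valued function $\gamma$ on pairs from $(2^\om)^\om$ such that
$$
\gamma(a,b)\gamma(b,c)=\gamma(a,c)\qquad\text{and}\qquad
\gamma(a,b)\in\cH\ \Leftrightarrow\ aE_1b.
$$
In the two examples, this gives a reduction of $E_1$ to the coset relation and
to the equivalence relation itself, respectively.

We shall put new topologies on $\cH$ by letting it act on metric spaces. Let
$\M$ be the following groupoid. Its objects are the pseudometrics $d\leq1$ on
$\om$, with completions $Y_d$. An arrow from $d$ to $d'$ is an isometry $\phi$
of $Y_{d'}$ onto $Y_d$, recorded by the matrix $\mu_{ij}=d(i,\phi(j))$. The
matrices that occur are those that glue $d$ and $d'$ into a pseudometric on
$\om\sqcup\om$ and in which every row and every column has infimum $0$. This is
a $G_\delta$ condition, and composition is continuous because
$$
(\mu\nu)_{il}=\inf_j(\mu_{ij}+\nu_{jl})=\sup_j|\mu_{ij}-\nu_{jl}|.
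$$
So $\M$ is a Polish groupoid.

\begin{defi}
A {\em frame} is a Borel functor $m\colon\cH\to\M$. If $x\mapsto m(x)$ is
continuous on objects, then
$$
\cL=\{(\gamma,\mu)\in\cG\times\M : s(\mu)=m(s(\gamma)),\ t(\mu)=m(t(\gamma))\}
$$
is a Polish groupoid over $X$, with a projection $\pi\colon\cL\to\cG$. We
identify $\gamma\in\cH$ with $(\gamma,m(\gamma))$ and let $\wh\cH$ be the
closure of $\cH$ in $\cL$. The frame is {\em closable} if
$\wh\cH\cap\pi\inv(\cH)=\cH$.
\end{defi}

The constant frame given by the zero pseudometric is closable. Countably many
frames have a {\em join}, obtained by placing the metric spaces side by side at
distance $1$. It induces on $\cH$ the supremum of the given topologies, and a
join of closable frames is closable.

A {\em norm} is a function $\|\cdot\|\colon\cH\to[0,1]$ that vanishes on units
and satisfies $\|\gamma\inv\|=\|\gamma\|$ and
$\|\alpha\beta\|\leq\|\alpha\|+\|\beta\|$. A set $N$ is an {\em entourage} if
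$\cH$ is covered by countably many analytic sets $S\subseteq\cH$ with
$S\inv S\subseteq N$. A {\em gauge} is a Borel norm for which all the sets
$\{\|\gamma\|<\eps\}$ are entourages. The next two lemmas also hold, with the
same proofs, for $\Sig$ and $\Del$ in place of analytic and Borel.

\begin{lemma}\label{interp}
Let $u\colon\cH\to[0,1]$ be Borel and let $D\subseteq\cH\times\Q_{>0}$ be
analytic and contain all $(1_x,r)$. Suppose that $D$ is {\em safe}, meaning that
$$
u(\gamma_1^{\pm1}\cdots\gamma_n^{\pm1})\leq r_1+\dots+r_n
$$
whenever $(\gamma_i,r_i)\in D$ and the product is defined. Then there is a Borel
norm $\|\cdot\|\geq u$ with $\|\gamma\|\leq r$ for all $(\gamma,r)\in D$.
\end{lemma}

\begin{proof}
By reflection, a safe analytic set lies in a safe Borel subset of
$\cH\times\Q_{>0}$. Closing this under inverses and products, with weights
added, gives a safe analytic set again. Alternate these two steps $\om$ times.
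The union $D'$ is Borel, safe and closed under both operations. Put
$\|\gamma\|=\inf(\{1\}\cup\{r:(\gamma,r)\in D'\})$.
\end{proof}

\begin{lemma}\label{metrise}
If $\cH=N_0\supseteq N_1\supseteq\cdots$ are symmetric Borel entourages with
$N_{k+1}^3\subseteq N_k$, then there is a gauge such that
$\|\gamma\|<2^{-k}\Rightarrow\gamma\in N_k\Rightarrow\|\gamma\|\leq2^{-k}$.
\end{lemma}

\begin{proof}
Let $f(\gamma)=\inf\{2^{-k}:\gamma\in N_k\}$. The usual metrisation argument
gives $f(\gamma_1\cdots\gamma_n)\leq2\sum_i f(\gamma_i)$. Apply Lemma
\ref{interp} with $u=f/2$ and $D=\{(\gamma,r):r>f(\gamma)\}$.
\end{proof}

\section{Results}

We can now describe what is proved. The first result concerns the coset relation
$gE_Hg'\Leftrightarrow g\inv g'\in H$ of a subgroup $H$.

\begin{thm}\label{groups}
Let $H$ be an analytic subgroup of a Polish group $G$. Then exactly one of the
following holds.
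\begin{enumerate}
\item $E_1\leq_BE_H$.
\item For every analytic set $R\subseteq G\setminus H$, there is a Polishable
subgroup of $G$ that contains $H$ and is disjoint from $R$.
\end{enumerate}
In particular, a Borel subgroup $H$ is Polishable if and only if
$E_1\not\leq_BE_H$.
\end{thm}

The closest earlier result is Solecki's theorem \cite{s:coset}, which is the
last assertion for abelian $H$. So the existence of a Polish group topology on a
Borel subgroup is decided by the Borel degree of its coset space, with no
reference to the algebra. For example, we have the following.

\begin{cor}\label{stab}
Suppose a Polish group $G$ acts in a Borel way by automorphisms of a Borel
equivalence relation $E$ that is Borel reducible to an orbit equivalence
relation. Then the stabiliser of every $E$-class is Polishable.
\end{cor}

For equivalence relations, one cannot expect an outright reduction to an orbit
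relation in the analytic case. Indeed, consider isomorphism of countable
well-orders, with all ill-founded orders put into one further class. This
relation is analytic and has no perfect set of inequivalent points, so it avoids
$E_1$. But it has a non-Borel class, whereas orbits are Borel. The statement
that survives is one about pairs.

\begin{thm}\label{relations}
Let $E$ be an analytic equivalence relation on a standard Borel space $X$, and
let $\equiv$ be isometry of separable Banach spaces. Then exactly one of the
following holds.
\begin{enumerate}
\item $E_1\leq_BE$.
\item $(E,R)\leq_B{\equiv}$ for every analytic $R\subseteq X^2\setminus E$.
\end{enumerate}
\end{thm}

For Borel $E$ one may take $R$ to be the complement of $E$, and this special
case is the reducibility form of the question of Kechris and Louveau \cite{kl}
and Hjorth and Kechris \cite{hk}. The form with bireducibility is false, as
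Calderoni and Motto Ros \cite{cm} observed. Positive results for hypersmooth
relations, for certain treeable relations and for $\sigma$-smooth relations are
due to Kechris and Louveau \cite{kl}, Conley, Lecomte and Miller \cite{clm} and
de Rancourt and Miller \cite{rm}. Chen \cite{chen} showed that Borel relations
with a suitably uniform family of Polish topologies on their classes are
bireducible with orbit relations.

The analytic version is the one needed for the relations studied in \cite{flr}.
It tells us when isomorphic invariants can be traded for isometric ones.

\begin{cor}
Let $\mathcal A$ be a Borel class of separable Banach spaces. Either $E_1$ Borel
reduces to isomorphism on $\mathcal A$, or, for every analytic set $R$ of pairs
of non-isomorphic spaces in $\mathcal A$, there is a Borel map from $\mathcal A$
to the separable Banach spaces sending isomorphic spaces to isometric ones and
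pairs in $R$ to non-isometric ones.
\end{cor}

Both theorems come from the following one. Call a set of arrows {\em negligible}
if it contains no arrow with both ends in $X'$, for some comeagre
$X'\subseteq X$.

\begin{thm}\label{groupoids}
Suppose $E_1$ does not embed into $\cG/\cH$, and let $B_0,B_1,\ldots\subseteq\cG$
be Borel sets containing $\cH$. After restricting to a dense $G_\delta$ set of
objects, $\cH$ has a closable frame such that
\begin{enumerate}
\item $\wh\cH$ is a Polish groupoid with open source and target maps,
\item each $\pi\inv(B_n)$ is comeagre in $\wh\cH$,
\item $\pi$ maps $\wh\cH$, minus a negligible set, into each $B_nB_n\inv$.
\end{enumerate}
\end{thm}

The idea of measuring closed sets by means of translates, and of refining the
topology along the Borel hierarchy, comes from Solecki \cite{s:coset}. Our
construction of copies of $E_1$ descends from that of \cite{kl}. Without
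commutativity, the difficulty is that the large coordinates of such a copy are
only seen through the small ones. We overcome this by using the construction
twice in Section \ref{s:cube}: its first failure produces a parametrised family
of arrows rich enough to serve as every coordinate in the second attempt. The
passage from Theorem \ref{groupoids}, which ignores a meagre set, to Theorem
\ref{relations}, which does not, is by the Gandy--Harrington method of
\cite{hkl}.

\section{A calculus of generic arrows}\label{s:clouds}

In this and the next two sections, $\cH$ carries a closable frame and
topological terms refer to $\cL$. To {\em discard} is to replace $X$ by a dense
$G_\delta$ subset and restrict everything to it. We do this countably often
without changing notation, and a {\em closed} subset of $\cH$ is one that is
relatively closed after discarding. When $X$ is a point, nothing is ever
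discarded.

\begin{defi}
A {\em cloud} is a non-empty Polish space $\Omega$ with a Borel map into $\cH$
under which negligible sets have meagre preimages. A {\em piece} of $\Omega$ is
a non-empty open subset. Clouds that agree on a dense $G_\delta$ set are
identified.
\end{defi}

We do not distinguish notationally between a point of a cloud and its image. The
units over a non-empty open subset of $X$ form a cloud.

\begin{lemma}\label{normal}
Given countably many clouds, each with a countable base, we may remove meagre
sets from them and from $X$ so that they map continuously into $\cL$ and
$s(U),t(U)$ are clopen for all basic open $U$.
\end{lemma}

\begin{proof}
First restrict each cloud $\Omega$ to a dense $G_\delta$ set of continuity. For
basic $U$, let $U^s$ be the interior of $\ov{s(U)}$. If $\Omega'\subseteq\Omega$
is a dense $G_\delta$, the analytic set $s(U\cap\Omega')$ is non-meagre in every
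non-empty open subset of $U^s$, hence comeagre in $U^s$. So there are dense
$G_\delta$ sets $X=X_0\supseteq X_1\supseteq\cdots$ such that, with
$\Omega_n$ the set of points having both ends in $X_n$,
$$
X_{n+1}\cap\ov{s(U)}=X_{n+1}\cap U^s\subseteq s(U\cap\Omega_n),
$$
and likewise for $t$. For $x\in\bigcap_n X_n$, each $\Omega_n$ is then dense in
the Polish spaces $s\inv(x)$ and $t\inv(x)$, and so is $\bigcap_n\Omega_n$.
Restrict to $\bigcap_n X_n$ and $\bigcap_n\Omega_n$.
\end{proof}

We always assume that the clouds in use have this form, so $s$ and $t$ are open
on them. A cloud has an inverse $\Omega\inv$. If $t(\Omega)$ meets $s(\Lambda)$,
the space of composable pairs is a cloud $\Omega\Lambda$, whose projections to
the factors are open. Each of its pieces contains one of the form
$\Omega'\Lambda'$ with $t(\Omega')=s(\Lambda')$. Whenever we pass to a piece of
a product, we take it of this {\em trimmed} form.

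Write $\Omega\preceq Z$ if comeagre many points of $\Omega$ map into the set
$Z$. Write $\Omega\preceq\Lambda$ if $\Omega\preceq\ov\Lambda$, the closure in
$\cL$ of the image of $\Lambda$. We have three rules.

\begin{itemize}
\item[(C1)] If $\Omega\preceq\Omega'$, then $\Omega\Lambda\preceq\Omega'\Lambda$
whenever the left side is defined, which it is if
$t(\Omega')\subseteq s(\Lambda)$. The same holds on the other side.
\item[(C2)] $\Omega\Omega\inv$ contains the units over $s(\Omega)$. So
$\Lambda\preceq\Lambda\Omega\Omega\inv$ if $t(\Lambda)\subseteq s(\Omega)$.
\item[(C3)] After discarding,
$\ov\Omega\;\ov\Lambda\subseteq\ov{\Omega\Lambda}$, and $s,t$ are open on
$\ov\Omega$.
\end{itemize}

For (C1), approximate a point of $\Omega$ by points of $\Omega'$, and use the
openness of $s$ on $\Lambda$ to approximate the second factor by points
composable with these. For (C3), include among the basic pieces the preimages
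$O\cap\Omega$ of basic open sets $O\subseteq\cL$. Then $s(O\cap\Omega)$ is
clopen, so it equals $s(O\cap\ov\Omega)$, and likewise for $t$. Thus a
composable pair from $\ov\Omega\times\ov\Lambda$ is a limit of composable pairs
from $\Omega\times\Lambda$.

\begin{defi}
A closed set $Z$ is {\em thick over} an open set $A\subseteq X$ if, for every
cloud $C$ with $t(C)\subseteq A$, there are a piece $C'$ of $C$ and a cloud
$\Gamma$ with $\Gamma C'\preceq Z$. It is {\em small} if it is thick over no
non-empty open set. A cloud $W$ is {\em thick} if $\ov W$ is thick over $t(W)$.
\end{defi}

Here and below, such a statement includes that the product is defined, and we
take it trimmed. Thickness of a given closed set does not depend on the frame. A
set that is thick over open sets with dense union in $A$ is thick over $A$. It
follows that $W$ is thick if none of its pieces has small closure.

The next lemma is the familiar kernel argument for covering by closed sets, as
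in \cite{s:cover}.

\begin{lemma}\label{cover}
Let $R\subseteq\cH$ be analytic and let $\mathcal F$ be a family of closed sets.
Either countably many members of $\mathcal F$ cover $R$ up to a negligible set,
or there is a cloud in $R$ none of whose pieces is $\preceq$ a member of
$\mathcal F$.
\end{lemma}

\begin{proof}
Map a Polish space continuously onto $R$, and remove all open sets whose image
can be covered as in the first alternative. Suppose the remainder $\Omega$ is
non-empty. Then no piece of it has an image that can be so covered. In
particular, no piece has negligible image, so closed nowhere dense subsets of
$X$ have nowhere dense preimages under $s$ and $t$. Thus $\Omega$ is a cloud. If
a piece were $\preceq Z\in\mathcal F$, then, $Z$ being closed, its image would
lie in $Z$ up to a negligible set.
\end{proof}

\section{Embedding $E_1$}\label{s:cube}

A {\em bouquet} is a Polish space $T$ with finitely many cloud structures
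$d\colon T\to\cH$, its {\em leaves}, all having the same source map. If $C$ is a
cloud, $CT$ is again a bouquet. The {\em double} of $T$ is the space of pairs
$(\theta,\theta')$ with the same source. The {\em cross arrows} of such a pair
are the arrows $d(\theta)\inv d'(\theta')$, where $d,d'$ are leaves. A bouquet
$S$ is {\em subordinate} to $T$ if each of its leaves is a leaf of $T$ composed
with a continuous open map $S\to T$.

\begin{defi}
A cloud $C$ {\em escapes} a closed set $Z$ over a bouquet $T$ if $t(C)=s(T)$
and, for every $S$ subordinate to $T$ and every piece $Q$ of $CS$, some point of
the double of $Q$ has no cross arrow in $Z$.
\end{defi}

\begin{lemma}\label{cube}
Let $A\subseteq X$ be non-empty and open, and let $Z_0,Z_1,\ldots$ be closed
sets covering $\cH|A$ up to a negligible set. Suppose that, for each $n$ and
each bouquet $T$, some cloud escapes $Z_0\cup\dots\cup Z_n$ over some piece of
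$T$. Then $E_1$ embeds into $\cG/\cH$.
\end{lemma}

\begin{proof}
All bouquets and clouds below can be taken from a countable family fixed in
advance: close off under fibre products, basic pieces and a choice of escaping
clouds. So we may normalise them all at once and assume that the $Z_n$ are
relatively closed and cover $\cH|A$.

Fix $\nu\colon\om\to\om$ with $\nu(k)\leq k$ that takes each value infinitely
often. For binary sequences of equal length, put $u\sim_nv$ if $u(i)=v(i)$
whenever $\nu(i)\geq n$. The union of the $\sim_n$ on $2^\om$ is a copy of
$E_1$.

Given clouds $C_0,\dots,C_{k-1}$, a {\em $k$-configuration} is a family of {\em
links} $c_{u,n}\in C_n$, for $u\in2^k$ and $n<k$, such that $c_{u,n}=c_{v,n}$
when $u\sim_nv$, and such that the products
$$
d_u=c_{u,k-1}\cdots c_{u,1}c_{u,0}
$$
are defined and have a common source. The $0$-configurations are the units over
$A$. The $k$-configurations form a bouquet with leaves $d_u$. It is an iterated
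fibre product along a finite tree, so its projection to any subtree is open. A
$(k+1)$-configuration consists of two {\em halves}, indexed by the last bit,
that share their source and their links of level $>\nu(k)$.

Fix complete metrics on $\cL$ and on the clouds. We choose pieces $T_k$ of the
space of $k$-configurations, clouds $C_k$, and open sets
$U_{u,n}\subseteq C_n$ and $O_{u,v}\subseteq\cL$ with the following properties.
\begin{enumerate}
\item $C_k$ escapes $Z_0\cup\dots\cup Z_k$ over a piece $T_k'$ of $T_k$, and both
halves of each point of $T_{k+1}$ lie in $C_kT_k'$.
\item On $T_k$ we have $c_{u,n}\in U_{u,n}$ and $d_u\inv d_v\in O_{u,v}$. These
sets have diameter at most $2^{-k}$, and $\ov{U_{ui,n}}\subseteq U_{u,n}$ and
$\ov{O_{ui,vj}}\subseteq O_{u,v}$.
\item If $u,v\in2^k$ and $u\sim_{\nu(k)}v$, then $O_{u0,v1}$ is disjoint from
$Z_0\cup\dots\cup Z_{\nu(k)}$.
\end{enumerate}

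Suppose $T_k$ is given. Choose $C_k$ and $T'_k$ by the hypothesis and put
$n=\nu(k)$. Let $P$ be the open set of $(k+1)$-configurations whose halves lie
in $C_kT_k'$ and which satisfy $d_{ui}\inv d_{vj}\in O_{u,v}$ for all $u,v,i,j$.
It contains a point $p$ with two equal halves. We move $p$ within $P$, treating
the $\sim_n$-classes $I\subseteq2^k$ one at a time and keeping the two halves
equal on the classes not yet treated.

In either half, the links of level $\leq n$ indexed by $I$ form a point of
$C_nS$, where $S$ is a bouquet subordinate to $T'_n$. Indeed, each leaf
belongs to a copy of an $n$-configuration, and this copy lies in $T'_n$ by (1).
Let $Q$ be a small piece of $C_nS$ around the common value of the two halves. By
openness of the projections, each point of the double of $Q$ extends to a
configuration close to $p$ whose halves agree on the remaining classes. The
links above level $n$ cancel, so the cross arrows of this point are the
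$d_{u0}\inv d_{v1}$ with $u,v\in I$. As $C_n$ escapes, we may choose it so that
none of them is in $Z_0\cup\dots\cup Z_n$. This condition is open, so it is
preserved when the later classes are treated. At the end, let $T_{k+1}$ be a
sufficiently small neighbourhood of $p$.

For $a,b\in2^\om$, let $c_{a,n}\in C_n$ and $\gamma(a,b)\in\wh\cH$ be the points
determined by the sets $U_{a|k,n}$ and $O_{a|k,b|k}$. Then $\gamma$ is
continuous, $\gamma(a,b)\gamma(b,c)=\gamma(a,c)$, and $\gamma(a,b)$ has its ends
in $A$. If $a\sim_nb$ with $n\geq1$, then
$$
\gamma(a,b)=(c_{a,n-1}\cdots c_{a,0})\inv(c_{b,n-1}\cdots c_{b,0})\in\cH.
$$
Suppose instead that $a\not\sim_nb$ for all $n$. The least $k$ with
$a(k)\neq b(k)$ and $\nu(k)\geq n$ satisfies $a|k\sim_{\nu(k)}b|k$. Interchanging
$a$ and $b$ if necessary, we have $a(k)=0$ for this $k$ for infinitely many $n$.
By (3), $\gamma(a,b)$ lies in no $Z_n$, and so is not in $\cH$. As the frame is
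closable, $\pi(\gamma(a,b))\notin\cH$. Thus $\pi\circ\gamma$ is an embedding.
\end{proof}

For the rest of this section and the next, we assume that $E_1$ does not embed
into $\cG/\cH$. Here is the first use of Lemma \ref{cube}.

\begin{lemma}\label{weak}
There is a cloud $K_0$ with dense target such that, for each of its pieces $W$,
\begin{enumerate}
\item[(a)] $\ov{W\inv W}$ is thick over $t(W)$,
\item[(b)] for every cloud $L$ with dense target, there are a piece $L'$ of $L$
and clouds $\Gamma_1,\Gamma_2$ with $\Gamma_1L'\Gamma_2\preceq W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a closed set $Z$ {\em good} if there is a cloud $D$ with the following
property. For every piece $D_0$ of $D$ and every cloud $C$ for which $CD_0$ is
defined, $\Gamma Q\preceq Z$ for some cloud $\Gamma$ and some piece $Q$ of
$CD_0$.

We claim that if none of $Z_0,\dots,Z_n$ is good, then some cloud escapes their
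union over a piece of any given bouquet $T$. We find $C$ and a piece $T'$ of $T$
so that, for each leaf $d$ and each $i\leq n$,
\begin{equation}\label{bad}
\text{no piece $Q$ of $CT'$, read through $d$, has $\Gamma Q\preceq Z_i$ for any
$\Gamma$.}
\end{equation}
Begin with $T'=T$ and with $C$ the units over $s(T)$. To meet one more
requirement, use that $D=CT'$, read through $d$, does not witness that $Z_i$ is
good. This lets us shrink $CT'$ and multiply it on the left by a new cloud.
Earlier requirements persist, since the new factor can be absorbed into
$\Gamma$.

Now let $S$ be subordinate to $T'$, and let $Q$ be a piece of $CS$. If one cross
arrow lay in $Z_i$ throughout a piece of the double of $Q$, this would
contradict \eqref{bad}, with the inverse of the first half as $\Gamma$. So the
points with no cross arrow in $Z_0\cup\dots\cup Z_n$ are dense in the double.
This proves the claim.

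By Lemmas \ref{cube} and \ref{cover}, for each non-empty open $A$ there is a
cloud in $\cH|A$ all of whose pieces have good closure. Let $J$ be a disjoint
union of such clouds, with $A$ ranging over a countable base, and put
$K_0=J\inv$. Fix a piece $W$ of $K_0$, and let $D$ witness that the closure of
$W\inv$ is good.

Taking units for $C$, we get $\Gamma_0D_0\preceq W\inv$ for some $\Gamma_0$ and
some piece $D_0$. Let $C$ be any cloud with $t(C)\subseteq s(\Gamma_0)$. Goodness,
applied to $C\Gamma_0$ and $D_0$, gives $\Gamma C'\Lambda\preceq W\inv$, where
$\Lambda$ is a piece of $\Gamma_0D_0$. Hence
$$
\Gamma C'\preceq\Gamma C'\Lambda\Lambda\inv\preceq W\inv W.
$$
So $\ov{W\inv W}$ is thick over a non-empty open subset of $t(W)$. As this also
holds for all pieces of $W$, (a) follows.

For (b), apply goodness to $L\inv L$ and $D$. We get
$\Gamma L_1\inv L_2D'\preceq W\inv$ for some pieces $L_1,L_2,D'$, that is,
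$(L_2D')\inv L_1\Gamma\inv\preceq W$.
\end{proof}

In the second use of Lemma \ref{cube}, every level is built from $K_0$.

\begin{prop}\label{kernel}
There is a cloud $K$ with dense target all of whose pieces are thick.
\end{prop}

\begin{proof}
By Lemmas \ref{cube} and \ref{cover}, applied to the small closed sets and to
all $A$ in a countable base, it is enough to show the following. Let
$Z_0,\dots,Z_n$ be small, let $S$ be a bouquet, and let $W$ be a piece of $K_0$
with $t(W)=s(S)$. Then some point of the double of $WS$ has no cross arrow in any
$Z_i$.

There are finitely many requirements, say $r$, each concerning two leaves and
one $Z_i$. By Lemma \ref{weak}(b) with $L=K_0^r$, there are pieces
$W_1,\dots,W_r$ of $K_0$ such that
$$
\Gamma_1W_r\cdots W_1\Gamma_2\preceq W.
$$
Put $L_j=W_j\cdots W_1\Gamma_2$ and $L_0=\Gamma_2$. Then
$L_r\inv L_r\preceq W\inv W$. The requirements are open and $s$ is open on $S$.
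So, as in (C1), it suffices to meet them at a point of the double of $L_rS$. We
show by induction that the first $j$ of them are met at a point of the double of
$L_jS$. For $j=0$ there is nothing to prove.

Let $(\lambda,\lambda')$ be such a point for $j<r$, and pick
$\kappa\in W_{j+1}$ whose target is the common source of $\lambda$ and
$\lambda'$. The point $(\kappa\lambda,\kappa\lambda')$ of the double of
$L_{j+1}S$ has the same cross arrows. So there are a piece $V$ of $W_{j+1}$ and
pieces $U,U'$ of $L_jS$, with $s(U)=s(U')=t(V)$, such that the first $j$
requirements hold throughout $U\inv V\inv VU'$.

Suppose the next requirement fails throughout this set. Reading $U$ and $U'$
through the two leaves concerned, we then have
$$
U\inv V\inv VU'\preceq Z_i.
$$
Let $C$ be any cloud with $t(C)\subseteq t(U')$. The cloud $C(U')\inv$ has its
target in $t(V)$. So Lemma \ref{weak}(a) gives
$\Gamma C'(U'')\inv\preceq V\inv V$ for some $\Gamma$ and some pieces $C'$ of
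$C$ and $U''$ of $U'$. Therefore
$$
U\inv\Gamma C'\preceq U\inv\Gamma C'(U'')\inv U''\preceq U\inv V\inv VU'\preceq Z_i.
$$
Thus $Z_i$ is thick over $t(U')$, contrary to its being small.
\end{proof}

\section{Polishability}

Fix $K$ as in Proposition \ref{kernel}. We first show that thick sets contain
translates of symmetric thick sets.

\begin{lemma}\label{weil}
If $Z$ is thick over $A\neq\emptyset$, there are a piece $W$ of $K$ and a cloud
$\Gamma$ with $t(\Gamma)=t(W)\subseteq A$ and $\Gamma W\inv W\preceq Z$.
\end{lemma}

\begin{proof}
Apply thickness to the part of $KK$ with target in $A$, to get
$\Gamma_1W_1W_2\preceq Z$. The piece $W_1$ is thick and $t(W_2\inv)=t(W_1)$. So
$\Gamma_2W\inv\preceq W_1$ for some $\Gamma_2$ and some piece $W$ of $W_2$. Then
$\Gamma_1\Gamma_2W\inv W\preceq Z$.
\end{proof}

We shall use two immediate consequences of (C1) and (C2). If $t(\Gamma)=s(C)$
and $\Gamma C\preceq V$, then $C\inv C\preceq V\inv V$. And if $t(\Gamma)=t(W)$
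and $\Gamma W\inv W\preceq V$, then $(W\inv W)^2\preceq V\inv V$.

\begin{lemma}\label{refine}
Let $m$ be the given closable frame. After discarding, $m$ can be joined with
another frame to give a closable frame $m'$ with the following property. For
each basic piece $W$ of $K$, the $m$-closure of $W\inv W$ in $\cH$ is an
$m'$-neighbourhood of the units over $t(W)$.
\end{lemma}

\begin{proof}
Enumerate the basic pieces as $W_1,W_2,\ldots$. Put $N_0=\cH$ and, for $k\geq1$,
$$
N_k=\cH\cap\bigcup_{V\in\mathcal V_k}\ov{V\inv V},
$$
where $\mathcal V_k$ is a family of basic pieces whose targets are pairwise
disjoint and have dense union. We require of each $V\in\mathcal V_k$ that
$(V\inv V)^3\preceq N_{k-1}$, and that either $t(V)\cap t(W_k)=\emptyset$ or
$V\inv V\preceq W_k\inv W_k$. Every non-empty open set contains the target of
such a $V$. Indeed, the first requirement is met by applying Lemma \ref{weil}
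twice, starting from a member of $\mathcal V_{k-1}$, and the second by the
thickness of $W_k$. So a maximal family will do.

After discarding, the targets form clopen partitions. Then $N_k$ is closed and
symmetric and contains the units, and $N_{k+1}^3\subseteq N_k$ by (C3). As the
members of $\mathcal V_k$ are thick, every cloud has a piece $C$ with
$C\inv C\preceq N_k$. By (C3), its closure $S$ in $\cH$ satisfies
$S\inv S\subseteq N_k$ after discarding. So, by Lemma \ref{cover}, we may assume
that each $N_k$ is an entourage. Let $\|\cdot\|$ be the gauge given by Lemma
\ref{metrise}.

Apply the Jankov--von Neumann theorem to the sets $S$ covering $\cH$. This gives
Baire measurable maps $z_i\colon X\to\cH$, with $s(z_i(x))=x$ and $z_0(x)=1_x$,
such that $\inf_i\|z_i(x)\inv\gamma\|=0$ for all $\gamma\in\cH$ with source $x$.
Define
$$
n_{ij}(\gamma)=\|z_i(s(\gamma))\inv\,\gamma\,z_j(t(\gamma))\|.
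$$
Restrict this to a dense $G_\delta$ set of objects on which the $z_i$ and
$x\mapsto n(1_x)$ are continuous. The values of the $z_i$ remain arrows of the
unrestricted $\cH$. Then $n$ is a frame, and we let $m'$ be its join with $m$.
Since $n_{00}=\|\cdot\|$, each $N_k$ is an $m'$-neighbourhood of the units. Over
$t(W_k)$, it is contained in the $m$-closure of $W_k\inv W_k$.

It remains to see that $m'$ is closable. Suppose $\gamma_l\in\cH$ converge for
$m'$ to a point lying over $\gamma\in\cH$, with $n(\gamma_l)\to\mu\in\M$. As $m$
is closable, $\gamma_l\to\gamma$ for $m$. The $z_i$ are continuous and the $N_k$
are closed, so $\mu_{ij}<2^{-k}$ implies $n_{ij}(\gamma)\leq2^{-k}$. Every column
of $\mu$ has infimum $0$. Hence the isometries $\mu$ and $n(\gamma)$ agree on a
dense set, and are equal.
\end{proof}

\begin{lemma}\label{boundary}
Let $Z\subseteq\cH$ be $m$-closed, and let $U$ be the union of the $m'$-open sets
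$O\subseteq\cH$ with $O\setminus Z$ negligible. Then $Z\setminus U$ is small.
\end{lemma}

\begin{proof}
Suppose not. Proposition \ref{kernel} and Lemma \ref{weil}, applied to $m'$, give
$$
\Gamma V\inv V\preceq Z\setminus U
$$
with $V$ thick for $m'$ and $t(\Gamma)=t(V)$. In particular,
$\Gamma\preceq Z\setminus U$. By thickness, $\Gamma_1W\preceq V$ for some
$\Gamma_1$ and some basic piece $W$ of $K$. Cutting $\Gamma$ down to have target
$t(W)$, we get $\Gamma W\inv W\preceq Z$.

By (C3) for $m$ and Lemma \ref{refine}, $\Gamma N\subseteq Z$ up to a negligible
set, where $N$ is an $m'$-open set containing the units over $t(\Gamma)$. The set
$\Gamma N$ is $m'$-open. For if $\beta$ is close to $\gamma\eta\in\Gamma N$,
there is $\gamma'\in\Gamma$ close to $\gamma$ with $s(\gamma')=s(\beta)$, and
then $(\gamma')\inv\beta\in N$. Hence $\Gamma\preceq U$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groupoids}]
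Say that $B\subseteq\cG$ is {\em regular} for a closable frame if, after
discarding, there are an open set $U\subseteq\wh\cH$ and closed sets
$Z_k\subseteq\wh\cH$ such that each $Z_k\cap\cH$ is small and
$$
(\wh\cH\cap\pi\inv(B))\,\triangle\,U\subseteq\textstyle\bigcup_kZ_k.
$$
Taking preimages shows that this persists when the frame is replaced by a
closable join of it with other frames.

Every Borel set is regular for some closable frame. This is clear for open sets,
and countable unions are handled by joins. For complements, suppose $B$ is
regular for $m$, as witnessed by $U$. Pass to $m'$ and let $Z$ be the preimage of
$\wh\cH\setminus U$ in the new closure. Let $U'$ be the union of the basic open
sets $O$ for which $(O\cap\cH)\setminus Z$ is negligible. After discarding these
negligible sets, $U'\subseteq Z$, because $\cH$ is dense and $Z$ is closed. By
Lemma \ref{boundary}, the closed set $Z\setminus U'$ has small trace on $\cH$. So
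$U'$ witnesses that the complement of $B$ is regular.

Take a closable frame for which all the $B_n$ are regular. Discard so that no
non-empty open subset of $\cH$ is negligible. By Lemma \ref{cover} with
$\mathcal F=\emptyset$, each such set contains a cloud. A disjoint union of
countably many of these is a cloud $\Omega$ with $\ov\Omega=\wh\cH$. Now (C3)
gives (1).

No non-empty open $O\subseteq\cH$ is covered by countably many small closed sets.
Indeed, the cloud $\Omega K\inv K$ has a point mapped into $O$, and so a piece
mapped into $O$. By the Baire category theorem, a piece of the form $\Gamma W$,
with $W$ a piece of $K$, would be $\preceq$ one of the closed sets. As $W$ is
thick, that set would be thick over $t(W)$.

So in the definition of regularity for $B_n$, the $Z_k$ are nowhere dense. Also
$U$ is dense, since $\cH\setminus U\subseteq\bigcup_kZ_k$. This gives (2).

By the Kuratowski--Ulam theorem, $\pi\inv(B_n)$ is comeagre in the fibre of
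$\wh\cH$ with source $x$, for comeagre many $x$. If $\lambda\in\wh\cH$ joins two
such objects, then $\beta\mapsto\lambda\beta$ is a homeomorphism between their
fibres. So for some $\beta$, both $\beta$ and $\lambda\beta$ are in
$\pi\inv(B_n)$. This gives (3).
\end{proof}

We can now prove the results about subgroups.

\begin{proof}[Proof of Theorem \ref{groups}]
Suppose (1) fails, and let $R$ be analytic and disjoint from $H$. By reflection,
there is a Borel set $B\supseteq H$ with $BB\inv\cap R=\emptyset$. Apply Theorem
\ref{groupoids} with $X$ a point. Then $\wh H$ is a Polish group and
$H\subseteq\pi(\wh H)\subseteq BB\inv$. The subgroup $\pi(\wh H)$ is Polishable,
being a continuous injective image of $\wh H/\ker\pi$.

Conversely, suppose $f$ reduces $E_1$ to $E_H$, and put
$R=\{f(a)\inv f(b):(a,b)\notin E_1\}$. If $H'$ were as in (2), then $f$ would
reduce $E_1$ to the orbit equivalence relation $E_{H'}$, which is impossible. For
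the last assertion, take $R=G\setminus H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stab}]
The stabiliser $H$ of the class of $x$ is Borel, and $g\mapsto gx$ reduces $E_H$
to $E$. So $E_1\not\leq_BE_H$.
\end{proof}

For ideals, the word Borel can be replaced by analytic in the last assertion of
Theorem \ref{groups}, by \cite{s:ideals}. Our argument does not decide whether
this is so in general.

\begin{prob}
Is every analytic subgroup $H$ of a Polish group with $E_1\not\leq_BE_H$
Polishable?
\end{prob}

\section{Isometric invariants}

In this section $E$ is an analytic equivalence relation with $E_1\not\leq_BE$,
and $R$ is an analytic set disjoint from it. We may assume that $X=\om^\om$ and,
relativising, that $E$ and $R$ are $\Sig$. Gauges and frames are now $\Del$
functions on $X^2$ whose restrictions to all of $E$ have the defining properties.
For $S\subseteq X^2$, put
$$
S^\sharp=\{(y,y')\in E:\exists z\ \ (z,y),(z,y')\in S\}.
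$$
An {\em entourage} is now a $\Pii$ set $N$ such that $E$ is covered by the $\Del$
sets $S$ with $S^\sharp\subseteq N$. By reflection and selection, this is the
effective form of the earlier notion. Being a $\Del$ entourage, gauge or frame is
a $\Pii$ property of codes. We view a gauge as a pseudometric on each class. We
view a frame as a pseudometric on each $[x]_E\times\om$ in which every
$\{x\}\times\om$ is dense, and write $Y_x$ for its completion.

Apply Theorem \ref{groupoids} to $E$ on a dense open Polish subspace of the
Gandy--Harrington topology, with the $B_n$ listing all $\Del$ sets that contain
$E$. We get a Gandy--Harrington comeagre set $X^*$, a frame $m^*$ over it, and a
Polish groupoid $\wh E$. These objects need not be effective.

Call a tuple {\em generic} if it lies in a suitable Gandy--Harrington comeagre
set. Since projections are continuous and open, every non-empty $\Sig$ set of
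countable tuples has an element for which countably many prescribed subtuples are
all generic. We use the following two facts about $\wh E$.

\begin{itemize}
\item[(G1)] If $\alpha\in E$ is generic and $Q$ is a neighbourhood of $\alpha$
in $\wh E$, there is a $\Sig$ set $V\subseteq E$ containing $\alpha$ whose
generic elements lie in $Q$.
\item[(G2)] Let $(S_i)$ be a $\Del$ sequence of sets covering $E$. Every
non-empty open subset of $X^*$ contains a non-empty open set $A$ with the
following property. For some $i$ and some open $O\subseteq\wh E$ containing the
units over $A$, we have $O\cap E\subseteq S_i^\sharp$ up to a negligible set.
\end{itemize}

Fact (G1) holds because the Borel map $E\to\wh E$ is continuous on a comeagre
set. For (G2), the preimage of $\bigcup_i S_i$ is comeagre in $\wh E$. So some
$\pi\inv(S_i)$ is comeagre in a non-empty open set $Q$ with $A=t(Q)$ inside the
given set. The set $O=Q\inv Q$ is open. For comeagre many $y$, the set
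$\pi\inv(S_i)$ is comeagre in $Q\cap t\inv(y)$. If $\gamma=(y,y')\in O\cap E$
joins two such points, there is thus an $\alpha\in Q$ with both $\alpha$ and
$\alpha\gamma$ in $\pi\inv(S_i)$. So $\gamma\in S_i^\sharp$.

The next lemma turns these generic statements into effective ones that hold
everywhere.

\begin{lemma}\label{transfer}
Let $\Psi$ be a hereditary property of subsets of $E$ that is $\Pii$ on $\Sig$.
Suppose each non-empty $\Sig$ subset of $E$ has a non-empty $\Sig$ subset $V$
with $\Psi(V^\sharp)$. Then there are a $\Del$ partition $(A_n)$ of $X$ and a
symmetric $\Del$ entourage $F\subseteq\bigcup_nA_n^2$ such that
$\Psi(F\cap E\cap A_n^2)$ holds for all $n$.
\end{lemma}

\begin{proof}
By Lemma \ref{effcover} and reflection, there are $\Del$ sequences $(S_i)$ and
$(G_i)$ such that the $S_i$ cover $E$, $S_i^\sharp\subseteq G_i$, and
$\Psi(G_i\cap E)$. Say that $A\subseteq X$ is {\em served by} $i$ if each
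$(z,y)\in E$ with $y\in A$ lies in a $\Del$ set $S$ with
$S^\sharp\subseteq G_i$. This property of $A$ is $\Pii$ on $\Sig$.

Every non-empty $\Sig$ set has a non-empty $\Sig$ subset $A$ whose trace on $X^*$
is as in (G2), for some $i$ and $O$. By (G1), every non-empty $\Sig$ subset of
$E\cap(X\times A)$ has a non-empty $\Sig$ subset $V$ whose generic elements lie in
a set $Q$ with $Q\inv Q\subseteq O$. Then $V^\sharp\subseteq G_i$. Otherwise, the
triples $(z,y,y')$ witnessing the contrary would form a non-empty $\Sig$ set, and
a generic one would contradict (G2). By Lemma \ref{effcover}, $A$ is served by
$i$.

Applying Lemma \ref{effcover} once more, we find a $\Del$ partition $(A_n)$ of
$X$ and a $\Del$ sequence $(i_n)$ such that $A_n$ is served by $i_n$. Let
$F=\bigcup_n(G_{i_n}\cap G_{i_n}\inv\cap A_n^2)$.
\end{proof}

\begin{lemma}\label{gauge}
For every entourage $N$, there is a gauge $\rho$ such that $(x,y)\in N$ whenever
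$xEy$ and $\rho(x,y)<1$.
\end{lemma}

\begin{proof}
By (G2), $N$ contains $O\cap E$ up to a negligible set, for some open
$O\subseteq\wh E$ that contains the units over a dense open set. A generic
element of $E$ has a neighbourhood $Q$ with $(Q\inv Q)^3\subseteq O$. If $V$ is
given by (G1), then $(V^\sharp)^3\subseteq N$, since otherwise there would be a
generic counterexample.

So Lemma \ref{transfer} applies to the property $F^3\subseteq N$. It yields a
symmetric $\Del$ entourage $N'$ with $(N'\cap E)^3\subseteq N$. Iterate this by
dependent choice, apply Lemma \ref{metrise}, and double the resulting gauge,
truncating at $1$.
\end{proof}

In general one cannot select, in a Borel way, a sequence that is dense in each
class. We get around this by adding balls to the space as new points, whether
they are empty or not.

\begin{lemma}\label{frame}
For every gauge $\rho$, there is a frame $m$ with $m_{00}=\rho$ on $E$.
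\end{lemma}

\begin{proof}
Extend $E$ to $X'=X\sqcup(X\times\om^2)$ by declaring $(x,n,i)$ equivalent to
$x$. This relation is again $\Sig$ and avoids $E_1$, so the preceding lemmas apply
to it. We claim that $\rho$ extends to a gauge on $X'$ in which $y$ is a limit of
points of $\{x\}\times\om^2$ whenever $xEy$. Granting this, iterate by dependent
choice. At the end we have a pseudometric on the classes of $X\times I$, with $I$
countable, in which each $\{x\}\times I$ is dense in its class. This is the
desired frame.

To prove the claim, choose a $\Del$ family $(V_{n,i})$ such that, for each $n$,
the sets
$$
V_{n,i}(x)=\{y:xEy,\ (x,y)\in V_{n,i}\}
$$
cover $[x]_E$ and have diameter at most $2^{-n}$. Let $N$ relate $(x,n,i)$ to
$(x',n,i')$ when $V_{n,i}(x)\cup V_{n,i'}(x')$ has diameter at most
$3\cdot2^{-n}$, if $xEx'$. This is a $\Pii$ condition.

We check that $N$ is an entourage on $X\times\om^2$. Take a non-empty $\Sig$ set
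of equivalent pairs. Let $p$ denote the $X$-coordinate of the first entry and
$(x,n,i)$ the second entry, and shrink the set so that $n$ is fixed. Either
$V_{n,i}(x)$ is empty throughout, or, for some $l$, it meets $V_{n,l}(p)$ on a
non-empty $\Sig$ subset. In both cases we get a non-empty $\Sig$ subset $V$ with
$V^\sharp\subseteq N$, so Lemma \ref{effcover} applies. Let $\sigma$ be the gauge
given by Lemma \ref{gauge} for $N$.

Now join equivalent points of $X$ by edges of all rational weights $>\rho$, and
equivalent points of $X\times\om^2$ by edges of all rational weights $>\sigma$.
Join $(x,n,i)$ to each $y\in V_{n,i}(x)$ by an edge of weight $2\cdot2^{-n}$.
Consider a path of total weight $<1$ that starts at $y\in X$, runs through
$X\times\om^2$ and ends at $y'\in X$. Its first and last points in
$X\times\om^2$ are $N$-related. So $\rho(y,y')\leq3\cdot2^{-n}$, while the path
has weight at least $4\cdot2^{-n}$. Hence the edges are safe for the function $u$
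that equals $\rho$ on pairs from $X$ and is $0$ elsewhere. Lemma \ref{interp}
gives a pseudometric that equals $\rho$ on $X$ and is at most $\sigma$ on
$X\times\om^2$. It is therefore a gauge, and it is as claimed.
\end{proof}

Note that, for $y_kEx$, the arrows $m(x,y_k)$ converge in $\M$ if and only if each
sequence $((y_k,j))_k$ converges in $Y_x$ and the limits are dense in $Y_x$.

\begin{lemma}\label{complete}
There is a frame $m$ with the following property. If $y_kEx$ for all $k$,
$y_k\to y$ in $X$, and $m(x,y_k)$ converges in $\M$, then $(x,y)\notin R$.
\end{lemma}

\begin{proof}
Let $\cS$ be the $\Sig$ set of all $(x,y,(y_k))$ such that $(x,y)\in R$,
$y_kEx$, $y_k\to y$, and $m(x,y_k)$ converges for every $\Del$ frame $m$. If $\cS$
is empty, then by selection a $\Del$ sequence of frames already excludes every
candidate, and its join is as required. So suppose $\cS\neq\emptyset$. We show
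that, for a generic element of $\cS$, the arrows $(x,y_k)$ converge in $\wh E$ to
an arrow over $(x,y)$. This is a contradiction. Indeed, by reflection some $B_n$
has $B_nB_n\inv\cap R=\emptyset$, and Theorem \ref{groupoids}(3) applies.

Let $d^*\leq1$ be a complete metric for $X^*$, and put
$$
\rho^*(p,q)=d^*(p,q)+\sum_j2^{-j}m^*_{jj}(p,q).
$$
This extends to a continuous function on $\wh E$ that vanishes on the units.

We first claim that $(y_k)$ is generically $\rho^*$-Cauchy. Otherwise, there are
$\eps>0$ and a non-empty $\Sig$ set $\cS'\subseteq\cS$ such that, for generic
elements of $\cS'$, every tail of $(y_k)$ has $\rho^*$-diameter $>\eps$. Let
$\Psi(F)$ say that no element of $\cS'$ has $(y_k,y_l)\in F$ for all large $k,l$.
Suppose the generic elements of $V$ lie in a set $Q$ with $\rho^*<\eps$ on
$Q\inv Q$. Then $\Psi(V^\sharp)$ holds, since a counterexample could be taken
generic, together with its witnesses.

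By (G1) and Lemma \ref{transfer}, we get an entourage $F$ and a partition
$(A_n)$. It satisfies $\Psi(F\cap E)$, because a tail whose terms are pairwise
$F$-related lies in one $A_n$. Now Lemmas \ref{gauge} and \ref{frame} give a frame
for which no element of $\cS'$ converges. This contradicts $\cS'\subseteq\cS$.

So, generically, $y_k\to y$ in $X^*$, and each $((y_k,j))_k$ converges in the
metric space given by $m^*$. It remains to show that the limits are dense.
Otherwise, there are $i$, $\eps>0$ and a non-empty $\Sig$ set $\cS'\subseteq\cS$
whose generic elements satisfy
\begin{equation}\label{escape}
\lim_km^*_{ij}(x,y_k)>\eps\qquad\text{for all }j.
\end{equation}
Let $\Theta(U)$ say that no element of $\cS'$ has $(y_k,x)\in U$ for infinitely
many $k$. For $F\subseteq E$, let $\Psi(F)$ now say that $E$ is covered by the
$\Del$ sets $V$ with $\Theta((V\cap E)F)$. Both properties are hereditary and
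$\Pii$ on $\Sig$.

Suppose the generic elements of $W\subseteq E$ lie in a set $Q$ with
$m^*_{ii}<\eps/2$ on $Q\inv Q$. By (G1), every non-empty $\Sig$ subset of $E$ has
a non-empty $\Sig$ subset $V$ on whose generic elements $m^*_{ji}<\eps/2$, for
some fixed $j$. Then $\Theta(VW^\sharp)$ holds, because a generic counterexample
would contradict \eqref{escape} by the triangle inequality. So $\Psi(W^\sharp)$
holds by Lemma \ref{effcover}. Let $F$ and $(A_n)$ be given by Lemma
\ref{transfer}.

Fix an element of $\cS'$, and let $n$ be such that $x\in A_n$. Put
$F_n=F\cap E\cap A_n^2$. By selection and reflection, there are $\Del$ sequences
$(V_l)$ and $(U_l)$ such that the $V_l$ cover $E$,
$(V_l\cap E)F_n\subseteq U_l$, and $\Theta(U_l)$ holds. By Lemmas \ref{gauge} and
\ref{frame}, there is a frame $m$ such that $m_{00}<1$ implies membership in $F$,
on $E$. For $p\in X$ and $j\in\om$, the set
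$$
\beta(p,j)=\{q\in A_n:pEq,\ m_{j0}(p,q)<1/2\}
$$
consists of pairwise $F_n$-related points. So there is an $l$ with $(p,q)\in U_l$
for all $q\in\beta(p,j)$. This is a $\Pii$ condition, so we may select
$l=l(p,j)$ in a $\Del$ way.

The pull-back of a metric on $\om^\om$ by $p\mapsto(l(p,j))_j$ is a gauge. By
Lemma \ref{frame} and the definition of $\cS$, each sequence $(l(y_k,j))_k$ is
therefore eventually constant. Also $m(x,y_k)$ converges, so there is a $j$ with
$x\in\beta(y_k,j)$ for all large $k$. Hence, for one fixed $l$, we have
$(y_k,x)\in U_l$ for all large $k$. This contradicts $\Theta(U_l)$.
\end{proof}

Everything is now in place for the second main result.

\begin{proof}[Proof of Theorem \ref{relations}]
Suppose $f$ reduces $E_1$ to $E$, and let
$R=\{(f(a),f(b)):(a,b)\notin E_1\}$. A witness to $(E,R)\leq_B{\equiv}$,
composed with $f$, would reduce $E_1$ to isometry, and hence to an orbit
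equivalence relation. So (1) and (2) are incompatible.

Now suppose (1) fails, fix $R$, and let $m$ be given by Lemma \ref{complete}. On
the Borel set
$$
\tilde X=\{(x,\mu)\in X\times\M:s(\mu)=m(x)\},
$$
define an analytic equivalence relation by
$$
(x,\mu)\sim(y,\nu)\ \Leftrightarrow\ xEy\ \text{ and }\ \mu=m(x,y)\nu.
$$
Suppose $(y_k,\nu_k)\sim(x,\mu)$ and $(y_k,\nu_k)\to(y,\nu)$. Then
$m(x,y_k)=\mu\nu_k\inv$ converges, so $(x,y)\notin R$. Thus, whenever
$(x,y)\in R$, some basic open set $O\ni(y,\nu)$ misses the class of $(x,\mu)$.

This is a coanalytic condition, so $O$ can be selected in a Borel way. The points
$(x,\mu)$ for which a given $O$ is selected, for some $(y,\nu)$, form an analytic
set whose saturation is disjoint from that of $O$. Separate these two saturations
by a $\sim$-invariant Borel set. Doing this for all $O$ gives a $\sim$-invariant
Borel map $h\colon\tilde X\to2^\om$ such that
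\begin{equation}\label{inv}
h(x,\mu)=h(y,\nu)\ \Rightarrow\ (x,y)\notin R.
\end{equation}

The arrows $\mu$ with source $m(x)$ are the same thing as the dense sequences in
$Y_x$, and these form a dense $G_\delta$ subset of $Y_x^\om$. Let $O_l(x)$ be the
largest open subset of $Y_x^\om$ in which $\{\mu:h(x,\mu)(l)=1\}$ is comeagre. Let
$F_{l,n}(x)$ be the closure of its projection to $Y_x^n$, and put
$$
\mathbb A_x=\big(Y_x,(F_{l,n}(x))_{l,n}\big).
$$
This is a complete separable metric space with countably many closed relations.
Embed $Y_x$ into the Urysohn space in a Borel way, as in \cite{efprtt}. Since
category quantifiers preserve Borel sets, $x\mapsto\mathbb A_x$ is Borel.

If $xEy$, then $m(x,y)$ is an isometric isomorphism from $\mathbb A_y$ to
$\mathbb A_x$, because $h$ is invariant. Conversely, let $\phi$ be any isometric
isomorphism from $\mathbb A_y$ to $\mathbb A_x$. A closed subset of $Y^\om$ is
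determined by the closures of its finite projections, so $\phi$ carries
$\ov{O_l(y)}$ onto $\ov{O_l(x)}$ for every $l$. Hence $h(x,\phi\nu)=h(y,\nu)$ for
comeagre many $\nu$, and $(x,y)\notin R$ by \eqref{inv}.

Finally, by a theorem of Elliott, Farah, Paulsen, Rosendal, Toms and T\"ornquist
\cite[Theorem 2.2]{efprtt}, isometric isomorphism of complete separable metric
spaces with countably many closed relations is Borel reducible to an orbit
equivalence relation. By \cite{mel}, every orbit equivalence relation is Borel
reducible to $\equiv$. So $(E,R)\leq_B{\equiv}$.
\end{proof}

\end{document}
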